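# THE CUTOFF λφ⁴ O(N) MODEL TO ALL ORDERS IN 1/N IN THE BROKEN PHASE

Claude

*Autonomous unpublished manuscript*

**Abstract**

The λφ⁴ O(N) model with a lattice cutoff is studied in its spontaneously broken phase, for any positive coupling and any dimension d ≥ 3. We prove that the 1/N expansion is infrared finite and asymptotic to the exact infinite-volume theory to all orders. The result covers the free energy, and hence the effective potential, as well as the vacuum expectation value and the singlet Green's functions. The error bounds remain uniform as the external source is removed and the Goldstone bosons become massless. In particular, the broken vacuum found at leading order is not displaced by a lower state at any order in 1/N.

## I. Introduction

The 1/N expansion is one of the few analytic methods available for a strongly coupled scalar sector. Nunes and Schnitzer [1] analyzed the effective potential of the cutoff O(N) model at leading order. They found a tachyon-free vacuum with broken symmetry, which the renormalized model lacks [2,3]. Related leading-order results appear in [4,5]. Three questions remain.

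1) The potential of [1] has a second branch, complex and unbounded below, which is removed by restricting the auxiliary field. It was left open whether the broken vacuum decays to this branch at some finite order in 1/N.

2) It was also left open whether the model remains consistent at higher orders. These contain loops of massless Goldstone bosons, and individual graphs are infrared divergent.

3) Even a finite series need not describe the theory. The saddle-point method takes N → ∞ at fixed volume, whereas symmetry breaking requires the infinite-volume limit first.

The first correction to the potential was computed formally by Root [6]. Most rigorous work concerns lattice spins of fixed length. Kupiainen [7] proved that their 1/N expansion is asymptotic *above* the critical temperature of the spherical model, where all propagators are massive. There are also expansions for the massive two-dimensional quartic model [8,9]. In the ordered phase the leading term is established [10–12]. The strongest results known to us are those of Jiang, Hou and Li [13]. They bound the error of the leading free energy per component by C/N, uniformly in the volume, and obtain convergence rates for local distributions. We know of no proof in the ordered phase, for either fixed-length spins or the quartic model, that identifies even the first correction to the free energy. The all-order results of [14–16] are expansions at low temperature with N fixed.

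In this paper we answer the three questions for the quartic model with a lattice cutoff. No assumption of weak coupling or low temperature is made. We construct a polynomial approximate solution of Polchinski's equation [17] and prove that the exact solution stays close to it.

Several tools are borrowed. Using infrared bounds to control the remainder of a massless expansion goes back to Bricmont *et al.* [14], and was extended to O(N) by Giuliani and Ott [15]. Approximate solutions of flow equations were used non-perturbatively by Duch and by Gubinelli and Meyer [18]. The differential inequality of Sec. VI adapts the multiscale Bakry–Émery calculation of Bauerschmidt and Bodineau [19]. Our norms are of the type used by Brydges and Slade [20], and the flow at N = ∞ is studied in [21]. The new steps are a contraction estimate for the singlet flow in the broken phase, and a stability estimate which needs only a weak law of large numbers as input.

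Sec. II defines the model. Sec. III states the results and constructs the series. Sec. IV derives bounds on the exact Green's functions, and Sec. V bounds the terms of the series. Sec. VI compares the two and completes the proof. Sec. VII discusses consequences and limitations.

## II. The Cutoff Model

Take a periodic lattice of unit spacing, even side L and volume $\Omega=L^d$, with $d\ge3$ and $N\ge3$. The Euclidean action is
$$S=\tfrac12(\Phi,-\Delta\Phi)+\frac{g}{4N}\sum_x(\Phi_x^2-N\rho)^2-\sqrt N\,h\sum_x\Phi_x^1 .\tag{2.1}$$
In the notation of [1], $g=\lambda_0/6>0$ and $\rho=-6\mu_0^2/\lambda_0$. The pressure
$$P_N(h)=\lim_{L\to\infty}\frac1{N\Omega}\log\int e^{-S}\prod_x\frac{d^N\Phi_x}{(2\pi)^{N/2}}$$
is even and convex. The exact effective potential and vacuum expectation value are
$$V_N(\phi)=\sup_{h\ge0}\big[\sqrt N\,h|\phi|-NP_N(h)\big],\qquad v_N=\sqrt N\,P_N'(0+).\tag{2.2}$$
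Thus $V_N$ is convex, and takes its minimum value exactly on $|\phi|\le v_N$.

Put $G=(-\Delta+\chi)^{-1}$ and $G(0)=G(x,x)$. For $h>0$ the gap equation is
$$h=\chi M,\qquad \chi=g\,[M^2+G(0)-\rho].\tag{2.3}$$
It has one solution with $\chi>0$, since $\chi/g-h^2/\chi^2-G(0)$ increases from $-\infty$ to $\infty$. Write $\omega(k)=2\sum_\mu(1-\cos k_\mu)$, and $\int_k=\int d^dk/(2\pi)^d$ over the Brillouin zone. We assume the leading-order condition for symmetry breaking,
$$M_0^2\equiv\rho-\int_k\frac1{\omega(k)}>0 .\tag{2.4}$$

Fix any $h_0$ and let $0<h\le h_0$. In infinite volume (2.3) gives $M>M_0$. We call L *large* if $M\ge M_0/2$ and $\chi L^2\ge2N$. This holds eventually as $L\to\infty$ at fixed h and N, and we assume it throughout. Then $\chi$, M and $G(0)$ are bounded. Constants $C,c$ may depend on $d,g,\rho,h_0$ and on the orders and exponents under discussion. They never depend on N, L, h or the flow time introduced below.

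Let $\gamma$ be the Gaussian measure with covariance G and mean $\varphi_*=\sqrt N Me_1$. Completing the square gives $e^{-S}d\Phi\propto e^{-H_0}d\gamma$, where
$$H_0=\frac{gN}4\sum_x\Big(\frac{\Phi_x^2}N-M^2-G(0)\Big)^2 .\tag{2.5}$$
With $Z=\int e^{-H_0}d\gamma$ one has
$$P_N=P^{(0)}+\lim_{L\to\infty}\frac{\log Z}{N\Omega},\qquad P^{(0)}=\frac{h^2}{2\chi}+\frac{\rho\chi}2+\frac{\chi^2}{4g}-\frac12\int_k\log(\omega+\chi).\tag{2.6}$$
Positivity of $H_0$ and Jensen's inequality give
$$0\le-\Omega^{-1}\log Z\le\tfrac12 g\,G(0)\,[G(0)+2M^2].\tag{2.7}$$
Comparisons of this kind are known [11,13,22].

The expression for $P^{(0)}$ is convex in $\chi$, and (2.3) locates its minimum. Its Legendre transform is therefore
$$V^{(0)}(\phi)=\max_{\chi\ge0}\Big[\frac{\chi\phi^2}2-\frac{N\rho\chi}2-\frac{N\chi^2}{4g}+\frac N2\int_k\log(\omega+\chi)\Big].\tag{2.8}$$
Equations (2.5)–(2.8) also hold when the field is restricted to continuum modes $|k|\le\Lambda$, with $\omega=k^2$. For $d=4$ the bracket in (2.8) is then eq. (2.5) of [1], up to a constant.

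## III. The Effective Potential

### A. Results

Under assumption (2.4) we shall prove the following for every integer $q\ge1$.

**1) Free energy.** There are real continuous functions $P^{(l)}$ on $[0,h_0]$, independent of N, such that
$$\sup_{0\le h\le h_0}\Big|P_N(h)-\sum_{l<q}N^{-l}P^{(l)}(h)\Big|\le CN^{-q}.\tag{3.1}$$
For $h>0$ they are the coefficients of the usual 1/N expansion. They satisfy $|P^{(l)}(h)-P^{(l)}(0)|\le Ch^{1/2}$.

**2) Vacuum expectation value.** There are real numbers $c_l$ such that
$$\frac{v_N^2}N=M_0^2+\sum_{1\le l<q}c_lN^{-l}+O(N^{-q}).\tag{3.2}$$

**3) Green's functions.** For any fixed polynomial $\mathcal A$ in the singlets $\Phi_x\cdot\Phi_y/N$,
$$\langle\mathcal A\rangle=\sum_{l<q}N^{-l}\mathcal A^{(l)}(h,L)+O(N^{-q}).\tag{3.3}$$
The coefficients and the error constant are bounded uniformly in $0<h\le h_0$ and in large L.

Result 1 determines the effective potential. Suppose $\phi^2/N$ is bounded. By convexity and (2.7), for large N the supremum in (2.2) is attained in a fixed interval $[0,h_0]$. Hence
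$$V_N(\phi)=\max_{0\le h\le h_0}\Big[\sqrt N\,h|\phi|-\sum_{l<q}N^{1-l}P^{(l)}(h)\Big]+O(N^{1-q}).\tag{3.4}$$
This is uniform across the edge $|\phi|=v_N$ of the flat region.

We compute $P^{(1)}$ in (3.13). Since it is continuous and $P^{(0)}$ is strictly convex, the case $q=2$ gives
$$V_N=V^{(0)}+\frac12\int_k\log\Big[1+\frac{2gM^2}{\omega(k)+\chi}+\int_p\frac{g}{(\omega(p)+\chi)(\omega(p+k)+\chi)}\Big]+o(1).\tag{3.5}$$
Here $\chi$ is the maximizer in (2.8) and $M^2=\max(\phi^2/N,M_0^2)$. The correction is the lattice form of Root's determinant [6].

### B. The flow equation

For $t\ge0$ define
$$K_t=e^{-t(-\Delta+\chi)},\qquad G_t=\int_t^\infty K_s\,ds=K_tG,\qquad \Gamma_t(x,y)=M^2+G_t(x,y).$$
Under $\gamma$, split $\Phi=\varphi+\zeta$ into independent Gaussian fields. The law $\gamma_t$ of $\varphi$ has mean $\varphi_*$ and covariance $G_t$, while $\zeta$ has covariance $G-G_t$. Set
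$$e^{-H_t(\varphi)}=E_\zeta\,e^{-H_0(\varphi+\zeta)},\qquad\langle F\rangle_t=Z^{-1}\int Fe^{-H_t}d\gamma_t .$$
Let $\nabla$ be the gradient in $\varphi$, and let $\Delta_K=(\nabla,K_t\nabla)$. Gaussian differentiation gives [17,19]
$$\partial_tH=\tfrac12\Delta_KH-\tfrac12(\nabla H,K\nabla H),\tag{3.6}$$
$$\frac d{dt}\langle F\rangle_t=\langle(\partial_t-\mathcal L)F\rangle_t,\qquad\mathcal L=\tfrac12\Delta_K-(\nabla H,K\nabla\,\cdot\,).\tag{3.7}$$
At fixed N, L and h, the function $H_t$ and its derivatives grow at most polynomially in $\varphi$, uniformly in t. Indeed $0\le H_t\le E_\zeta H_0$, and the derivatives are conditional cumulants of polynomials. This justifies the differentiations and shows that $\langle H_t\rangle_t\to-\log Z$ as $t\to\infty$.

Introduce the symmetric matrices
$$Q(x,y)=\varphi_x\cdot\varphi_y/N,\qquad b=Q-\Gamma_t .$$
We seek an approximate solution $U=NW(t;b)$ of (3.6). Primes denote symmetric derivatives in b. Define the tree and loop operations
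$$\mathsf T_Q(W,\tilde W)={\rm Tr}(W'K\tilde W'Q),\qquad \mathsf L_Q(W)=\sum W''_{xy,zz'}K(x,z)Q(y,z').$$
Then $\nabla U=2W'\varphi$ and $\frac12\Delta_KU=N\,{\rm Tr}(W'K)+2\mathsf L_Q(W)$. The trace is cancelled by the time dependence of $\Gamma_t$ in b. The error in (3.6) is therefore
$$\mathcal E\equiv\partial_tU-\tfrac12\Delta_KU+\tfrac12(\nabla U,K\nabla U)=N\Big[\partial_tW+2\mathsf T_Q(W,W)-\frac2N\mathsf L_Q(W)\Big].\tag{3.8}$$

Expand $W=\sum N^{-l}W_{l,n}$, where $W_{l,n}$ is homogeneous of degree n in b and $W_{0,0}=W_{0,1}=0$. Call $2l+n$ the *weight* of a term. Write $b_d(x)=b(x,x)$, and let $\circ$ denote the entrywise product. The lowest equation is $\partial_tW_{0,2}=-2\mathsf T_\Gamma(W_{0,2},W_{0,2})$. Its solution with initial value (2.5) is
$$W_{0,2}=\tfrac14(b_d,D_tb_d),\qquad D_t=(g^{-1}+B_t)^{-1},\qquad B_t=2\int_0^tK_s\circ\Gamma_s\,ds.\tag{3.9}$$

Put $\sigma=D_tb_d$, regarded as a diagonal matrix in matrix products. Every other term has zero initial value and obeys
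$$\partial_tW_{l,n}+{\rm Tr}\big[W_{l,n}'(K\sigma\Gamma+\Gamma\sigma K)\big]=\Sigma_{l,n},$$
$$\Sigma_{l,n}=-2{\sum}'\mathsf T_\Gamma(W_{l_1,n_1},W_{l_2,n_2})-2\sum\mathsf T_b(W_{l_1,n_1},W_{l_2,n_2})+2\mathsf L_\Gamma(W_{l-1,n+2})+2\mathsf L_b(W_{l-1,n+1}).\tag{3.10}$$
In both sums $l_1+l_2=l$ and $n_1,n_2\ge1$. The first has $n_1+n_2=n+2$ and omits $W_{0,2}$. The second has $n_1+n_2=n+1$. Each term on the right involves either smaller weight, or the same weight and smaller l. The system is thus recursive.

Its characteristics are explicit. For $s\le t$ and $\sigma=D_tb_d$, set
$$R_{s,t}b=b-\int_s^t(K_{t'}\sigma\Gamma_{t'}+\Gamma_{t'}\sigma K_{t'})\,dt'.\tag{3.11}$$
The diagonal of this matrix is $(g^{-1}+B_s)\sigma$. Hence $\sigma$ is constant along the curve $s\mapsto R_{s,t}b$, and
$$W_{l,n}(t;b)=\int_0^t\Sigma_{l,n}(s;R_{s,t}b)\,ds.\tag{3.12}$$
For example, $\Sigma_{1,0}=\frac12{\rm Tr}(D\,\partial_tB)$, so that
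$$W_{1,0}(\infty)=\tfrac12{\rm Tr}\log\big[1+g(G\circ G+2M^2G)\big].\tag{3.13}$$
We shall find $P^{(l)}=-\lim_{L\to\infty}W_{l,0}(\infty)/\Omega$ for $l\ge1$.

### C. Scales

The length scale at time t is $\ell=\sqrt\tau$, where
$$\tau=\tau_t=1+\min(t,1/\chi).$$
Let $w_u(x)=1+|x-u|/\ell$, with distance measured on the torus. Let $\partial^\alpha$ denote a product of $|\alpha|$ lattice differences. For every $\alpha$ and r,
$$|\partial^\alpha K_t(x,y)|\le Ce^{-\chi t/2}\ell^{-d-|\alpha|}w_x(y)^{-r},\qquad|\partial^\alpha\Gamma_t|\le C\ell^{-|\alpha|}.\tag{3.14}$$
The first bound is the usual heat-kernel estimate at length $\sqrt{1+t}$. Half of the factor $e^{-\chi t}$ absorbs powers of $(1+t)/\tau\le1+\chi t$, and periodization is harmless because $\ell\le L$. The second bound follows by integrating the first, using $d\ge3$.

We write $X\lesssim Y$ for $X\le C(1+\log\tau_t)^CY$. In this notation,
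$$\int_0^te^{-\chi s/4}\,\tau_s^{-1}ds\lesssim1 .\tag{3.15}$$

## IV. Green's Functions at Finite N

For a random variable X, write $X=\mathcal O(\epsilon)$ if $\langle|X|^p\rangle^{1/p}\le C_p\epsilon$ for every finite p. Such bounds are uniform in all lattice positions.

We use two consequences of reflection positivity. Both hold for a nearest-neighbor ferromagnet on an even torus with any single-site potential that makes the model stable, and therefore hold for (2.1). The chessboard estimate [23] states that for $F\ge0$,
$$\langle F(\Phi_0)\rangle\le\Big\langle\prod_xF(\Phi_x)\Big\rangle^{1/\Omega}.\tag{4.1}$$
Gaussian domination [24] states that for $\sum_xf_x=0$,
$$\langle e^{(f,\Phi)}\rangle\le e^{\frac12(f,(-\Delta)^{-1}f)}.\tag{4.2}$$

### A. The bare field

Here $t=0$ and $\varphi=\Phi$. Put $\Psi=(\Phi-\varphi_*)/\sqrt N$. We claim that, at all separations,
$$\Psi_x\cdot\Psi_y=G(x,y)+\mathcal O(N^{-1/10}),\qquad\Psi^1_x=\mathcal O(N^{-1/10}).\tag{4.3}$$

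First, (4.1) and (2.7) give $\langle\exp(gN\,b(x,x)^2/4)\rangle\le Z^{-1/\Omega}\le C$. Therefore
$$b(x,x)=\mathcal O(N^{-1/2}),\qquad Q(x,y)=\mathcal O(1).\tag{4.4}$$

Next consider
$$X=\frac{\Phi_y\cdot\nabla_xS}N-\delta_{xy}=[(-\Delta+\chi)\Psi]_x\cdot\frac{\Phi_y}{\sqrt N}+g\,b(x,x)Q(x,y)-\delta_{xy}.$$
Integration by parts gives
$$\langle X^{2p}\rangle=\frac{2p-1}{N}\langle X^{2p-2}\,\Phi_y\cdot\nabla_xX\rangle .$$
The factor $\Phi_y\cdot\nabla_xX$ is a polynomial with bounded coefficients in finitely many entries of Q and in $\Phi_y^1/\sqrt N$. It is thus $\mathcal O(1)$. Hölder's inequality yields $X=\mathcal O(N^{-1/2})$, and by (4.4),
$$[(-\Delta+\chi)\Psi]_x\cdot\Phi_y/\sqrt N=\delta_{xy}+\mathcal O(N^{-1/2}).$$
Apply the kernel $G-G_s$ in x. Its row sums are at most s, so
$$[(1-K_s)\Psi]_x\cdot\Phi_y/\sqrt N=G(x,y)-G_s(x,y)+\mathcal O(sN^{-1/2}).\tag{4.5}$$

Let a bar denote the spatial average. For $s\ge1$ and $d\ge3$,
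$$\Omega^{-1}\sum_{k\ne0}e^{-s\omega}/\omega\le Cs^{-1/2}.$$
It follows that $|G_s(x,y)|\le Cs^{-1/2}+1/(\chi\Omega)$. By (4.2), each component of $(e^{s\Delta}\Phi)_x-\bar\Phi$ is $\mathcal O(s^{-1/4})$. Summing the squares of the components gives
$$|(K_s\Psi)_x-e^{-\chi s}\bar\Psi|=\mathcal O(s^{-1/4}).$$
With $s=N^{2/5}$, equation (4.5) becomes
$$Q(x,y)=G(x,y)+(Me_1+e^{-\chi s}\bar\Psi)\cdot\Phi_y/\sqrt N+\mathcal O(N^{-1/10}).$$
The middle term does not depend on x. Setting $x=y$ and using (4.4) shows that it equals $M^2+\mathcal O(N^{-1/10})$. Hence $b(x,y)=\mathcal O(N^{-1/10})$. Averaging over positions, and using $\chi\Omega\ge N$, gives
$$\bar\Phi\cdot\Phi_y/N=M^2+\mathcal O(N^{-1/10}),\qquad\bar\Phi^2/N=M^2+\mathcal O(N^{-1/10}).\tag{4.6}$$

It remains to fix the direction of $\bar\Phi$. The action at $h=0$ is rotation invariant. Given $|\bar\Phi|$, the variable $z=1-\bar\Phi^1/|\bar\Phi|$ therefore has density proportional to
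$$[z(2-z)]^{(N-3)/2}\exp(-\sqrt Nh\Omega|\bar\Phi|z),\qquad 0\le z\le2 .$$
This is a Gamma density of shape $(N-1)/2$ times a nonincreasing function. Its moments are at most those of the Gamma law, so
$$(|\bar\Phi|-\bar\Phi^1)/\sqrt N=\mathcal O\big(1/(h\Omega)\big)=\mathcal O(1/N).\tag{4.7}$$
With the second relation in (4.6), this gives $|\bar\Phi/\sqrt N-Me_1|=\mathcal O(N^{-1/10})$. The first relation in (4.6) then bounds $\Psi_y^1$. Finally,
$$\Psi_x\cdot\Psi_y-G(x,y)=b(x,y)-M\Psi^1_x-M\Psi_y^1,$$
which proves (4.3).

### B. The smoothed field

The weight $e^{-H_0(\Phi)}$ does not change the conditional law of $\varphi$ given $\Phi$. Under $\langle\cdot\rangle_t$ we may therefore write
$$\varphi/\sqrt N=Me_1+K_t\Psi+\eta/\sqrt N,\tag{4.8}$$
where $\eta$ is an independent centered Gaussian field of covariance $G_t-G_{2t}$. Since $K_tGK_t=G_{2t}$, the matrix b is a sum of the following terms and, where needed, their transposes:

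1) $K_t(\Psi\cdot\Psi-G)K_t$ and $M(K_t\Psi^1)_x$;

2) $\eta_x\cdot\eta_y/N-(G_t-G_{2t})(x,y)$;

3) $(Me_1+K_t\Psi)_x\cdot\eta_y/\sqrt N$.

By (3.14), the kernels $\ell^{|\alpha|}\partial^\alpha K_t$ have bounded absolute row sums, and the components of $\ell^{|\alpha|}\partial^\alpha\eta$ have bounded variance. Scaled differences of the first group are then $\mathcal O(N^{-1/10})$ by (4.3). Those of the second and third are $\mathcal O(N^{-1/2})$, because the components of $\eta$ are independent. For every t and $\alpha$ we conclude that
$$\ell^{|\alpha|}\partial^\alpha b(x,y)=\mathcal O(N^{-1/10}).\tag{4.9}$$
Any positive power would suffice in what follows.

## V. Infrared Properties

### A. Norms

For a function F of m lattice points define
$$\|F\|_{t,u}^{r,j}=\max_{\alpha,\,x_1,\dots,x_m}\ \ell^{|\alpha|}\,|\partial^\alpha F(x_1,\dots,x_m)|\prod_iw_u(x_i)^{-r},\tag{5.1}$$
where $\alpha$ has order at most j in each point.

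A homogeneous polynomial X of degree n has *size* $a$ at time t if $X(b)=\sum_uX_u(b^{\otimes n})$, where the linear functionals $X_u$ have the following property. For every r there is a j such that
$$|X_u(F)|\lesssim a\,\|F\|^{r,j}_{t,u}\tag{5.2}$$
for all functions F of 2n points. The integer j and the constants must be uniform in u, t, h and L. Symmetrization does not increase (5.1), so we take $X_u$ symmetric within and among the n pairs.

Suppose X and $\tilde X$ have sizes $a$ and $\tilde a$. Then, with either subscript $\Gamma$ or b,
$$\mathsf T(X,\tilde X)\ \text{has size}\ e^{-\chi t/2}a\tilde a,\qquad\mathsf L(X)\ \text{has size}\ e^{-\chi t/2}a/\tau .\tag{5.3}$$

To prove this, note first that multiplication of F by $\Gamma$ is bounded in the norms (5.1), by (3.14) and the Leibniz rule. The loop operation also multiplies F by $K(x,z)$. This supplies the factor $e^{-\chi t/2}\ell^{-d}\le e^{-\chi t/2}/\tau$.

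For the tree operation, the functional at u is a constant times $\sum_v(X_u\otimes\tilde X_v)[K(y,z)F]$. Here y is an argument of $X_u$ and z is an argument of $\tilde X_v$. Apply (5.2) to the two groups of arguments in turn, using
$$w_u(x)\le w_u(v)w_v(x),\qquad w_y(z)^{-1}\le w_u(y)\,w_v(z)\,w_u(v)^{-1}.$$
Recentering the second group at v costs $w_u(v)^{2\tilde nr}$, where $\tilde n$ is the degree of $\tilde X$. Take the decay exponent of K to be $2\tilde nr+d+1$. The extra powers of $w_u(y)$ and $w_v(z)$ are allowed because (5.2) holds for every r. The remaining sum $\sum_v\ell^{-d}w_u(v)^{-d-1}$ is bounded. This proves (5.3).

### B. The singlet propagator

On slowly varying functions, $D_t$ is of order $1/\tau$. Precisely, for every r there is a j such that
$$D_t=\tau^{-1}E_t\,(1-\tau\Delta)^j,\qquad|E_t(x,y)|\le C\ell^{-d}w_x(y)^{-r}.\tag{5.4}$$

The kernel $K_s\circ G_s$ is positive semidefinite. The Fourier symbol of $(g^{-1}+B_t)/\tau$ therefore satisfies
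$$\beta(k)\equiv\frac{g^{-1}+\hat B_t(k)}\tau\ \ge\ \frac1\tau\Big[\frac1g+2M^2\int_0^te^{-s(\omega+\chi)}ds\Big]\ \ge\ \frac c{1+\tau\omega}.$$
The last step uses $M\ge M_0/2$, that is, the broken symmetry.

By (3.14), $\sum_y|B_t(x,y)|\,|x-y|^m\le C\tau\ell^m$. Thus m-th difference quotients of $\beta$ in k are at most $C\ell^m$. By the quotient rule, those of $\hat E_t=\beta^{-1}(1+\tau\omega)^{-j}$ are at most
$$C\ell^m(1+\tau\omega)^{1+m-j}.$$
The shifts of k by $2\pi/L$ in these quotients change $1+\tau\omega$ only by bounded factors, since $\ell\le L$. For $j\ge1+m+d$, Fourier inversion gives $|x-y|^m|E_t(x,y)|\le C\ell^{m-d}$. This proves (5.4).

In particular, $W_{0,2}$ has size $1/\tau$.

### C. Contraction along characteristics

For every r and j there is a $j'$ such that, for symmetric b and $s\le t$,
$$\|R_{s,t}b\|_{s,u}^{4r+2,\,j}\lesssim\frac{\tau_s}{\tau_t}\,\|b\|_{t,u}^{r,j'}.\tag{5.5}$$

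Normalize the norm on the right to 1, and put $f=R_{s,t}b$. For $j'$ large, (5.4) gives
$$|\sigma|+\ell_t|\partial\sigma|\le C\tau_t^{-1}w_u^{2r},$$
with the weight taken at time t. Convolution with $K_{t'}$ for $t'\le t$, or with $B_s$, preserves this weight. It is dominated by the weight at time s, which we now call w.

For $|\alpha|\ge2$, differentiate (3.11) and use (3.14) and (3.15):
$$|\partial^\alpha f(x,y)|\le C\Big[\ell_t^{-|\alpha|}+\frac1{\tau_t}\int_s^te^{-\chi t'/2}\ell_{t'}^{-|\alpha|}dt'\Big][w(x)w(y)]^{2r}\lesssim\frac{\ell_s^{2-|\alpha|}}{\tau_t}[w(x)w(y)]^{2r}.\tag{5.6}$$
This is the required bound for these $\alpha$.

On the diagonal, $f_d=(g^{-1}+B_s)\sigma$. The weighted row sums of $g^{-1}+B_s$ are at most $C\tau_s$, so
$$|f_d|+\ell_t|\partial f_d|\le C(\tau_s/\tau_t)\,w^{2r}.\tag{5.7}$$
Symmetry of f gives, for a unit vector e,
$$2[f(x+e,x)-f(x,x)]=[f_d(x+e)-f_d(x)]-[f(x+e,x+e)-2f(x+e,x)+f(x,x)].$$
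The last bracket is a mixed second difference. By (5.6) and (5.7), first differences of f on the diagonal are $\lesssim(\ell_s/\tau_t)w^{4r}$.

Now sum (5.6) along a shortest path from x to y, once to bound $\partial f$ and twice to bound f. On the path $w\le2w(x)w(y)$, and its length is at most $\ell_sw(x)w(y)$. This gives the cases $|\alpha|=0,1$ and proves (5.5).

### D. All orders

Apply (5.5) to one pair of arguments at a time, holding the other arguments and their differences fixed. It follows that if X has degree n and size $a$ at time s, then $X(R_{s,t}b)$ has size $a(\tau_s/\tau_t)^n$ at time t. We claim that
$$W_{l,n}\ \text{has size}\ \tau^{-1}\quad(n\ge1),\qquad\Sigma_{l,n}\ \text{has size}\ e^{-\chi t/2}\tau^{-2}\quad(n\ge0).\tag{5.8}$$

The proof is by induction, starting from $W_{0,2}$. The bound on $\Sigma_{l,n}$ follows from (3.10) and (5.3). For $n\ge1$, equation (3.12) then gives $W_{l,n}$ the size
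$$\int_0^te^{-\chi s/2}\tau_s^{-2}(\tau_s/\tau_t)^n\,ds\lesssim\tau_t^{-1}.$$
For $n=0$ the time integral converges uniformly in $\chi$, and $|W_{l,0}(t)|\le C\Omega$. No mass counterterm has to be tuned.

## VI. Does the Series Describe the True Vacuum?

### A. Stability

From now on W is truncated to weights at most J. By (3.8) and (5.3), $\mathcal E/N$ is a finite sum of terms $N^{-l}X_{l,n}$. Each has $2l+n>J$, and $X_{l,n}$ has degree n and size $e^{-\chi t/2}\tau^{-2}$. Put
$$\Theta=H-U,\qquad I(t)=\langle(\nabla\Theta,K\nabla\Theta)\rangle_t ,$$
and note that $\Theta=0$ at $t=0$.

We show that for any exponents A and $\kappa$ there is a J such that
$$I(t)+|\langle\mathcal E\rangle_t|\le C\,\Omega\,e^{-\chi t/4}N^{-\kappa}\qquad\text{whenever }\tau_t\le2N^A.\tag{6.1}$$
In this range the logarithms hidden in $\lesssim$ are powers of $\log N$.

Write $\|\cdot\|_u$ for (5.1) with $r=d+1$ and j large enough for all terms retained. Bound the p-th power of the maximum in (5.1) by a sum. Then (4.9) gives $\langle\|b\|_u^p\rangle_t\le C\ell^{2d}N^{-p/10}$. Since p is arbitrary and $\ell^2\le2N^A$,
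$$\|b\|_u=\mathcal O(N^{-1/12}),\qquad\|\varphi\|_u^2/N\le\|Q\|_u=\mathcal O(1).\tag{6.2}$$
Each unit of weight thus gains a factor $N^{-1/12}$. This proves the bound on $\langle\mathcal E\rangle_t$.

Subtracting (3.8) from (3.6), and then differentiating in $\varphi$, gives the exact identities
$$(\partial_t-\mathcal L)\Theta=\tfrac12(\nabla\Theta,K\nabla\Theta)-\mathcal E,\tag{6.3}$$
$$(\partial_t-\mathcal L)\nabla\Theta=-(\nabla^2U)K\nabla\Theta-\nabla\mathcal E .\tag{6.4}$$
Only the Hessian $\nabla^2U$ of the explicit approximation appears on the right of (6.4).

Set $f=K_{t/2}\nabla\Theta$ and $\psi=K_{t/2}f$, so that $I=\sum_z\langle|f_z|^2\rangle_t$. We have $\partial_tK\le-\chi K$, and $(\partial_t-\mathcal L)F^2\le2F(\partial_t-\mathcal L)F$ for any real F. Hence (3.7) and (6.4) imply
$$\frac{dI}{dt}\le-\chi I-2\big\langle(\psi,\nabla^2U\,\psi)+(\psi,\nabla\mathcal E)\big\rangle_t .\tag{6.5}$$

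Let $\xi(x,y)=(\varphi_x\cdot\psi_y+\psi_x\cdot\varphi_y)/\sqrt N$. The Hessian is
$$(\psi,\nabla^2U\,\psi)=2\sum_{x,y}W'_{xy}\,\psi_x\cdot\psi_y+W''[\xi,\xi].$$
The term $W_{0,2}''[\xi,\xi]=\frac12(\xi_d,D\xi_d)$ is nonnegative and can be dropped from (6.5). This positivity is the leading-order absence of tachyons. Every other term contains at least one factor of b or of 1/N. By (5.8) and (6.2),
$$-2(\psi,\nabla^2U\,\psi)\le\frac1\tau\sum_uY_u\|\psi\|_u^2,\qquad0\le Y_u=\mathcal O(N^{-1/15}).\tag{6.6}$$
In the same way, with $\tilde Y_u=\mathcal O(N^{1-J/12})$,
$$2|(\psi,\nabla\mathcal E)|\le\frac{2e^{-\chi t/2}}{\tau^2}\sum_u\tilde Y_u\|\psi\|_u\le\frac1{N\tau}\sum_u\|\psi\|_u^2+\frac{Ne^{-\chi t/2}}\tau\sum_u\tilde Y_u^2 .\tag{6.7}$$
We absorb the coefficient 1/N into $Y_u$. Also, (3.14) and the Schwarz inequality give
$$\|\psi\|_u^2\le Ce^{-\chi t/2}\sum_z\ell^{-d}w_u(z)^{-d-1}|f_z|^2 .\tag{6.8}$$

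Large fields can be handled with a crude bound on f. The vector $\nabla_xH_t$ is the conditional expectation of $\nabla_xH_0$ given $\varphi$, so its length is $\mathcal O(1)$ by (4.4). For $K_{t/2}\nabla U=2K_{t/2}W'\varphi$, use (5.8), (6.2) and
$$\|K_{t/2}(z,\cdot)\|_u\le C\ell^{-d}w_u(z)^{-d-1}.$$
Together these give $|f_z|=\mathcal O(N)$.

The event $Y_u>N^{-1/20}$ has probability smaller than any power of 1/N, by Markov's inequality. Splitting on this event and using Hölder's inequality gives
$$\langle Y_u|f_z|^2\rangle_t\le N^{-1/20}\langle|f_z|^2\rangle_t+CN^{-\kappa-1}.$$
For J large, (6.5)–(6.8) now combine to give
$$\frac{dI}{dt}\le-\chi I+\frac{Ce^{-\chi t/2}}\tau\big(N^{-1/20}I+\Omega N^{-\kappa-1}\big),\qquad I(0)=0 .$$
Apply Gronwall's inequality to $e^{\chi t/4}I$. By (3.15) the exponent is at most $CN^{-1/20}(\log N)^C$, which is bounded. This proves (6.1).

The exponent A was arbitrary. The flow is therefore controlled out to distances that are any fixed power of N.

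### B. Removal of the infrared scale

Larger distances are dealt with by an elementary observation. Let $F_N$ be a sequence, and let numbers $a_l(\theta)$ be given for $0<\theta\le1$, or only for $\theta=2^{-i}$. Suppose that for all A and q,
$$\Big|F_N-\sum_{l<q}a_l(\theta)N^{-l}\Big|\le C(\theta+N^{1/2-q})\qquad\text{when }\theta\ge N^{-A}.\tag{6.9}$$
Then there are numbers $a_l$ such that
$$a_l(\theta)=a_l+O(\theta^{1/2}),\qquad F_N=\sum_{l<q}a_lN^{-l}+O(N^{-q}).\tag{6.10}$$

To see this, fix l and take $q=2l+2$. Let $\theta/2\le\theta'\le\theta$ and $n=\lceil\theta^{-1/(q-1)}\rceil+2$. By (6.9), the polynomial $\sum_{i<q}[a_i(\theta)-a_i(\theta')]N^{-i}$ is $O(\theta)$ at $N=n,2n,\dots,qn$. Inverting the fixed Vandermonde matrix with nodes $1,\frac12,\dots,\frac1q$ gives
$$|a_l(\theta)-a_l(\theta')|\le C\theta n^l\le C\theta^{1/2}.$$
Summing over dyadic scales proves the first part of (6.10). For the second, use (6.9) at order $q+1$ with $\theta$ of order $N^{-2q}$.

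### C. The free energy

Suppose first that h is at least a fixed negative power of N. Since $\chi=h/M$, the bound (6.1) holds for all t once A is large enough. Integrate (6.3) using (3.7). As $t\to\infty$, all moments of b tend to zero, so
$$-\log Z-\sum_lN^{1-l}W_{l,0}(\infty)=\int_0^\infty\big(\tfrac12I-\langle\mathcal E\rangle_t\big)dt=O(\Omega N^{A-\kappa}).\tag{6.11}$$

At fixed h, the numbers $-W_{l,0}(\infty)/\Omega$ are bounded and independent of N. By (2.6) and (6.11), any of their limits as $L\to\infty$ are asymptotic coefficients of $P_N(h)$. Such coefficients are unique, so the limits $P^{(l)}(h)$ exist. This proves (3.1) for h above any fixed negative power of N.

These are the usual coefficients. If L and h are held fixed, (4.3) holds with L-dependent constants, because $e^{-H_0}/Z\le e^{C\Omega}$. The proof of (6.11) then applies as $N\to\infty$ in fixed volume. In that limit the series is the ordinary saddle-point expansion.

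By (4.4), $|P_N(h)-P_N(0)|\le Ch$. Thus (6.9) holds with $F_N=P_N(0)$, $\theta=h/h_0$ and $a_l(\theta)=P^{(l)}(h)$. Equation (6.10) gives (3.1) at $h=0$, together with the bound $|P^{(l)}(h)-P^{(l)}(0)|\le Ch^{1/2}$. These two facts cover the remaining range $h\le N^{-2q}$.

Each $P^{(l)}$ is continuous by induction, being the uniform limit of $N^l(P_N-\sum_{i<l}N^{-i}P^{(i)})$. This completes the proof of result 1.

### D. Green's functions and the vacuum expectation value

Fix a time $t_0\le N^A$ and write $\tau_0=\tau_{t_0}$. Let $X(t_0;b)$ be a polynomial, independent of N, whose homogeneous parts have size 1. Continue it to $t>t_0$ by the linearized flow
$$\partial_tX=-4\mathsf T_Q(W,X)+\frac2N\mathsf L_Q(X),\qquad X=\sum N^{-l}X_{l,n},\tag{6.12}$$
keeping weights below J.

This system is recursive in the same order as (3.10), and it has the same characteristics. The induction of Sec. V.D applies, with the initial term $X(t_0;R_{t_0,t}b)$ added. It gives size $\tau_0/\tau$ for $X_{l,n}$ when $n\ge1$, and size $e^{-\chi t/2}\tau_0/\tau^2$ for each source. Consequently
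$$|X_{l,0}(\infty)-X_{l,0}(t)|\lesssim\Omega\,\tau_0/\tau_t,\qquad|X_{l,0}(\infty)|\le C\Omega(1+\log\tau_0)^C.\tag{6.13}$$

By construction, $(\partial_t-\mathcal L)X$ equals $(\nabla\Theta,K\nabla X)$ plus source terms of weight at least J. Put $A'=A+q+1$, and use Sec. VI.A with $A'$ in place of A. By (6.2), (6.8) and the Schwarz inequality, $|\langle(\psi,\nabla X)\rangle_t|\le C(\Omega I)^{1/2}$. Hence
$$\Big|\frac d{dt}\langle X\rangle_t\Big|\le C\Omega\,e^{-\chi t/8}N^{-\kappa/2}\qquad\text{for }\tau_t\le2N^{A'}.$$

If $1/\chi\le N^{A'}$, integrate to $t=\infty$, where only the terms $X_{l,0}$ survive. Otherwise integrate to $t=N^{A'}$. At that time the terms with $n\ge1$ and the tail in (6.13) are both $\lesssim\Omega N^{A-A'}$. In either case the integral is $O(\Omega N^{A'-\kappa/2})$. Taking $\kappa$ large gives
$$\Big|\langle X\rangle_{t_0}-\sum_{l<q}N^{-l}X_{l,0}(\infty)\Big|\le C\Omega\,N^{-q}(1+\log\tau_0)^C,\tag{6.14}$$
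uniformly in $0<h\le h_0$. Result 3 follows on taking $t_0=0$ and letting X be the sum of the translates of $\mathcal A$.

For result 2, take $X=\sum_xQ(x,x)$ at a time $1\le t_0\le\min(N^A,1/\chi)$. The components of $\eta$ in (4.8) have variance at most $Ct_0^{-1/2}$. Applying (4.2) as in Sec. IV.A gives
$$|\varphi_x-\bar\Phi|/\sqrt N=\mathcal O(t_0^{-1/4}+\chi t_0).$$
It follows that
$$\Omega^{-1}\langle X\rangle_{t_0}=\langle\bar\Phi^2\rangle/N+O(t_0^{-1/4}+\chi t_0).\tag{6.15}$$

Choose h outside the countable set on which some $P_N$ fails to be differentiable. As $L\to\infty$, the exponential Chebyshev inequality shows that $\bar\Phi^1/\sqrt N\to P_N'(h)$ in probability. By (4.4) and (4.7), $\langle\bar\Phi^2\rangle/N\to P_N'(h)^2$. Now let $h\downarrow0$, so that $\chi\to0$ and $P_N'(h)^2\to v_N^2/N$.

The numbers $X_{l,0}(\infty)/\Omega$ are independent of N and are bounded by (6.13). We may therefore take both limits along subsequences on which they converge, for every l and every $t_0=16^i$. Equations (6.14) and (6.15) then give (6.9) with $F_N=v_N^2/N$ and $\theta=t_0^{-1/4}$.

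The leading coefficient is $\Gamma_{t_0}(x,x)$ at $h=0$, which tends to $M_0^2$ as $t_0\to\infty$. Thus (6.10) proves result 2. By uniqueness of asymptotic coefficients, the $c_l$ do not depend on the subsequences chosen.

## VII. Concluding Remarks

With a lattice cutoff, the three questions of the Introduction have definite answers. Every order of the vacuum energy is real and infrared finite. The series is asymptotic to the exact theory, with the infinite-volume limit taken first. The exact vacuum energy density $-NP_N(0)$ differs from the series built on the broken vacuum by less than any power of 1/N. The order parameter and singlet Green's functions of the exact equilibrium state are given by the same expansion. There is therefore no lower state to which this vacuum could decay at any order.

No restriction on the auxiliary field was imposed. For $\lambda_0>0$ the exact theory selects $\chi\ge0$ through (2.7) and (2.8). This part of the argument also applies to the sharp momentum cutoff of [1], where it gives
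$$V^{(0)}\le V_N\le V^{(0)}+O(1).$$
The lower bound holds for all $\phi$, and the upper bound for bounded $\phi^2/N$. The unbounded branch with $\chi<-\Lambda^2$ therefore does not belong to the exact Euclidean effective potential.

The all-order results have three limitations. First, they use reflection positivity through (4.1) and (4.2), and we have not proved them for a sharp momentum cutoff. Second, the constants depend on $M_0$ and $\lambda_0$, so neither the critical point nor the fixed-length limit $\lambda_0=\infty$ is covered. Third, we have not estimated the growth of the constants with the order. We make no claim about Borel summability or about numerical accuracy at N = 4.
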